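\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hi}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\lo}{\mathrm{lo}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Global wellposedness of the defocusing modified Benjamin-Ono equation below $H^{1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is $s_0<1/2$ such that the defocusing modified Benjamin-Ono equation is globally wellposed in $H^s(\R)$ for all $s>s_0$, with no restriction on the size of the data. Wellposedness was previously known only for $s\ge1/2$. After a gauge transformation, each high frequency piece of a solution is close to a large solution of the cubic Schr\"odinger equation. The main step is to prove that the $L^2$ Lipschitz constant of the defocusing cubic Schr\"odinger flow grows only polynomially with the mass. For the focusing sign we show that, for every $s<1/2$, no H\"older estimate for differences holds, whatever loss of derivatives is allowed.
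\end{abstract}

\section{Introduction}

We study real-valued solutions of the modified Benjamin-Ono equation
\begin{equation}\label{mBO}
u_t+\Hi u_{xx}+u^2u_x=0,\qquad u(0,x)=u_0(x),\qquad x\in\R,
\end{equation}
where the Hilbert transform $\Hi$ has symbol $-i\operatorname{sgn}\xi$. Smooth solutions conserve the $L^2$ norm and the energy
\[
E(u)=\int_\R\frac12u\Hi u_x+\frac1{12}u^4\,dx .
\]
Both terms of $E$ are nonnegative, so this is the defocusing equation. The scaling
\begin{equation}\label{scaling}
u_\nu(t,x)=\nu^{-1/2}u(t/\nu^2,x/\nu)
\end{equation}
preserves the equation and the $L^2$ norm. Kenig and Takaoka \cite{KT} proved that \eqref{mBO} is globally wellposed in $H^s$ for $s\ge1/2$. Our purpose is to go below this exponent, to data of infinite energy.

\begin{theorem}\label{thm:main}
There are exponents $\sigma<s_0<1/2$ such that the following holds for $s_0<s<1/2$. For every $u_0\in H^s$ and every $T>0$, the problem \eqref{mBO} has a unique solution
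\[
u\in C([0,T]:H^s)\cap Z_T^\sigma,
\]
where $Z_T^\sigma$ is the Bourgain space defined at the end of this section. The map $u_0\mapsto u$ is continuous from $H^s$ to $C([0,T]:H^s)$. If $u_0,u_0'$ have $H^s$ norm at most $R$, the corresponding solutions satisfy
\begin{gather}
\|u(t)\|_{H^s}\le C(R)(1+t)^{2-4s},\label{growth}\\
\sup_{0\le t\le T}\|u(t)-u'(t)\|_{L^2}\le C(R,T)\|u_0-u_0'\|_{H^{1/4}}.\label{weakLip}
\end{gather}
\end{theorem}

Negative times are covered by the symmetry $(t,x)\mapsto(-t,-x)$. Together with \cite{KT}, this gives the following.

\begin{corollary}
The problem \eqref{mBO} is globally wellposed in $H^s$ for every $s>s_0$.
\end{corollary}

The local theory of \cite{KT} holds for both signs of the nonlinearity, with a Lipschitz solution map. Below $H^{1/2}$ the two signs behave differently: for the focusing equation nothing like \eqref{weakLip} is true.

\begin{theorem}\label{thm:foc}
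Let $s<1/2$, $k\ge0$ and $\alpha>0$. There are times $t_n\to0$ and $H^\infty$ solutions $u_n,u_n'$ of $u_t+\Hi u_{xx}-u^2u_x=0$ on $[0,t_n]$, whose data tend to $0$ in $H^s$, such that
\[
\frac{\|u_n(t_n)-u_n'(t_n)\|_{H^{-k}}}{\|u_n(0)-u_n'(0)\|_{H^k}^{\alpha}}\to\infty .
\]
\end{theorem}

\begin{remark}
(i) Scaling suggests wellposedness of \eqref{mBO} for all $s\ge0$, and we do not reach this. The number $1/2-s_0$ given by the proof is effective but small, and we have not computed it. The range $0\le s\le s_0$ remains open.

(ii) Theorem \ref{thm:foc} shows that $s=1/2$ is the exact threshold for H\"older dependence in the focusing case. It does not exclude mere continuity.
\end{remark}

Let us recall the earlier work. Local wellposedness was proved for $s\ge1$ by Kenig and Koenig \cite{KK}, and for $s>1/2$ by Molinet and Ribaud \cite{MR2}, who adapted the gauge transformation of Tao \cite{Ta}. The endpoint was reached in \cite{KT} by localizing the gauge in frequency, and later without a gauge, for small mass, by Guo \cite{G}. The periodic problem is also wellposed in $H^{1/2}$ \cite{GLM}. For $s<1/2$ the solution map is not $C^3$ \cite{MR1}. In that range a priori bounds are available for $s>1/4$ \cite{G,Sch}, but they say nothing about differences of solutions. Wellposedness for any $s\in[0,1/2)$ is listed as open in \cite{By}.

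For several integrable relatives of \eqref{mBO}, the method of commuting flows gives wellposedness all the way down to scaling. This is the case for the Benjamin-Ono equation \cite{KLV} and for the derivative and cubic Schr\"odinger equations \cite{HKNV,HKV}. Equation \eqref{mBO} is not known to be integrable. For nonintegrable defocusing cubic Schr\"odinger equations, Ifrim, Martinez and Tataru \cite{IMT} obtained global bounds in the analogous regime, where the flow is not smooth; continuous dependence at that regularity is not addressed there.

We now describe the method. Near a large frequency $K$, and after a gauge transformation, $(K/2)^{1/2}u$ solves
\begin{equation}\label{NLS}
iq_t+q_{xx}=2|q|^2q
\end{equation}
up to an error $K^{-c}$, where $c>0$ is absolute. Approximations of this kind were used in \cite{CCT} to disprove uniform continuity. The $L^2$ norm of $q$ is $A\sim K^{1/2-s}$. Iterating the local theory for \eqref{NLS} gives a Lipschitz constant $\exp(CA^4)$, which overwhelms $K^{-c}$ as soon as $s<1/2$. We replace this by a power of $A$. Write
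\[
\mathcal L_qv=iv_t+v_{xx}-4|q|^2v-2q^2\bar v .
\]

\begin{proposition}\label{prop:NLS}
There is an absolute constant $C$ with the following property. Let $A\ge2$ and let $q$ be a Schwartz solution of \eqref{NLS} with $\|q(0)\|_{L^2}\le A$. Then every solution $v\in C([0,1]:L^2)$ of $\mathcal L_qv=0$ satisfies
\[
\sup_{0\le t\le1}\|v(t)\|_{L^2}\le A^C\|v(0)\|_{L^2}.
\]
\end{proposition}

By scaling and density, the time $t$ map of \eqref{NLS} is therefore Lipschitz on the ball of radius $A$ in $L^2$, with constant $C(1+|t|A^4)^C$. We have not found this statement in the literature. The proof starts from the classical expansion in squared eigenfunctions, due to Kaup \cite{Ka}. These eigenfunctions can be exponentially large. We remove the large part with the help of Beurling's estimate for harmonic measure. Integrability is used only for the model \eqref{NLS}.

We end this section with notation. We write $D=-i\partial_x$, $\langle\xi\rangle=(1+\xi^2)^{1/2}$ and $P_I=\one_I(D)$. The spectrum of a function is the support of its Fourier transform in $x$. The norms $L^p_{xT}$ and $L_T^qL_x^p$ are taken over $[0,T]\times\R$. For a small $\e>0$ we set
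\[
\theta=\tfrac12-\e,\quad b=\tfrac12+\e,\quad \beta=(3C_*+21)\e,\quad
\sigma=\tfrac12-\beta,\quad s_0=\tfrac12-\e,
\]
where $C_*\ge1$ is the absolute constant of Corollary \ref{cor:stab}. A constant $C$ in an exponent never depends on $\e$, although the constants implicit in $\lesssim$ may. We take $\e$ so small that $C\beta<10^{-3}$ for each of the finitely many such exponents that occur.

The spaces of Bourgain \cite{Bo} are defined by
\[
\|u\|_{X^a}=\|\langle\tau+\xi|\xi|\rangle^a\hat u\|_{L^2_{\tau\xi}},\qquad
\|u\|_{Y^a}=\|\langle\tau+\xi^2\rangle^a\hat u\|_{L^2_{\tau\xi}} .
\]
Let $Z_T^r$ and $Y_T$ be the spaces of restrictions to $[0,T]$ of elements of $\langle D\rangle^{-r}X^b$ and of $Y^b$. For $T\le1$ we use the norms
\begin{align*}
\|u\|_{Z_T^r}&=\|u(0)\|_{H^r}+\|\one_{[0,T]}\langle D\rangle^r(\partial_t+\Hi\partial_x^2)u\|_{X^{-\theta}},\\
\|q\|_{Y_T}&=\|q(0)\|_{L^2}+\|(i\partial_t+\partial_x^2)q\|_{Y_T^*},\qquad
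\|f\|_{Y_T^*}=\|\one_{[0,T]}f\|_{Y^{-\theta}} .
\end{align*}
On functions with positive spectrum, the norms of $X^a$ and $Y^a$ agree, and so do those of $Z_T^0$ and $Y_T$.

\section{Gauge transformation}\label{sec:gauge}

Let $T\le1$ and let $u$ solve \eqref{mBO} with $\|u\|_{Z_T^\sigma}\le R$. Outside $[0,T]$ we continue $u$ as a solution of the linear equation, so that $u$ is bounded in $H^\sigma$. Here and in Sections \ref{sec:nonlin} and \ref{sec:proof}, implicit constants may depend on $R$, and $K$ is a real number that is large in terms of $R$.

We use a frequency localized gauge in the spirit of \cite{Ta,KT}, but built from frequencies far below $K$. Put
\[
M=K^{1/10},\qquad u_\lo=P_{[-M,M]}u,\qquad \rho=u_\lo^2,\qquad
\Phi=\tfrac12\partial_x^{-1}P_{\{|\xi|\ge K^{-10}\}}\rho .
\]
Then $\Phi$ is real and $2\Phi_x=\rho+O(K^{-10})$. Since $\|\rho\|_{L^1}\lesssim1$ and $\|\rho_t\|_{L^1}\lesssim M^2$, we have
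\[
|\partial_x^{j+1}\Phi|\lesssim M^{j+1},\qquad|\partial_x^j\Phi_t|\lesssim M^{j+3}\qquad(j\ge0).
\]
Let $\varphi_0\in C_c^\infty$ equal $1$ near $0$, and define
\[
g=\varphi_0(D/M^2)e^{i\Phi}.
\]
The spectrum of $g$ lies in $|\xi|\lesssim K^{1/5}$. The function $g-e^{i\Phi}$ and its derivatives $\partial_t,\partial_x,\partial_x^2$ are $O(K^{-n})$ for every $n$. In particular $|g|=1+O(K^{-10})$ and $|g_x|\lesssim M$. With $g_+=g$ and $g_-=\bar g$, the Leibniz rule gives
\begin{equation}\label{conj}
(i\partial_t+\partial_x^2)(g_\pm w)=g_\pm\big(iw_t+w_{xx}\pm i\rho w_x+V_\pm w\big)+O\big(K^{-10}(|w|+|w_x|)\big),
\end{equation}
where $V_\pm=\mp\Phi_t\pm i\Phi_{xx}-\Phi_x^2$. Thus $g$ removes the first order term from the operator
\[
\mathcal P=i\partial_t+\partial_x^2+i\rho\,\partial_x .
\]

We record the structure of $\Phi_t$. By \eqref{mBO},
\[
\Phi_t=-\partial_x^{-1}P_{\{|\xi|\ge K^{-10}\}}\Big(u_\lo\Hi\partial_x^2u_\lo+\tfrac13\one_{[0,T]}\,u_\lo\partial_x(u^3)_\lo\Big).
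\]
After symmetrization, the quadratic term has a symbol of modulus at most $|\xi_1|\xi_1|+\xi_2|\xi_2||/|\xi_1+\xi_2|\le2M$. Up to a constant factor, the quartic term has the symbol
\[
\frac{\xi_2+\xi_3+\xi_4}{\eta}\,\one_{|\xi_1|\le M}\one_{|\xi_2+\xi_3+\xi_4|\le M}\one_{|\eta|\ge K^{-10}},\qquad\eta=\xi_1+\dots+\xi_4 .
\]
On the cube $\max|\xi_j|\le M/3$ the fraction symmetrizes to $3/4$. For $|\eta|\ge1$ its modulus is at most $M$. We let $V_0$ denote the remaining part of the quartic term, on which
\begin{equation}\label{V0}
K^{-10}\le|\eta|<1,\qquad\max|\xi_j|>M/3 .
\end{equation}
So all terms of $\Phi_t-V_0$ have symbols of size $O(M)$.

If $u'$ is a second such solution, with gauge $g'$, then $\|\Phi-\Phi'\|_{L^\infty_x}\lesssim(\log K)\|\rho-\rho'\|_{L^1_x}$. Hence
\begin{equation}\label{gdiff}
\|g-g'\|_{L^\infty_{xT}}\lesssim(\log K)\|u-u'\|_{L_T^\infty L_x^2}.
\end{equation}

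\section{Preliminaries}

We use the following standard facts; see \cite[Sections 2.3 and 2.6]{TaB}. They hold for the $X$ spaces and the $Y$ spaces alike.
\begin{itemize}
\item Multiplication by the indicator of a time interval is bounded on $X^{\pm\theta}$, uniformly in the interval. Consequently $\|u\|_{Z_T^r}$ is continuous in $T$ and tends to $\|u(0)\|_{H^r}$ as $T\to0$.
\item If $u\in Z_T^r$ is continued as a free wave and $\phi\in C_c^\infty(\R_t)$, then $\|\phi\langle D\rangle^ru\|_{X^b}\lesssim\|u\|_{Z_T^r}$.
\item We have $X^b\subset L_t^\infty L_x^2\cap L^6_{tx}\cap L_t^4L_x^\infty$ and $X^{2/5}\subset L^4_{tx}\cap L_t^4L_x^2$. By duality, $L^{4/3}_{tx}+L_t^{4/3}L_x^2\subset X^{-\theta}$.
\end{itemize}
Complex conjugation preserves $X^a$. All these norms depend only on $|\hat u|$. So in multilinear estimates we may assume that the space-time Fourier transforms are nonnegative, and only the size of a symbol matters.

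\begin{lemma}\label{lem:bil}
Let $B$ be a bilinear multiplier whose symbol has modulus at most $\langle|\xi_1|-|\xi_2|\rangle^{1/2-10\e}$. Then
\[
\|B(u,v)\|_{L^2_{tx}}\lesssim\|u\|_{X^\theta}\|v\|_{X^\theta}.
\]
The same holds in $Y^\theta$ if the symbol is bounded by $\langle\xi_1-\xi_2\rangle^{1/2-10\e}$.
\end{lemma}

\begin{proof}
The map $(\xi_1,\xi_2)\mapsto(\xi_1+\xi_2,\xi_1|\xi_1|+\xi_2|\xi_2|)$ has Jacobian $2||\xi_1|-|\xi_2||$ and is at most two-to-one off a null set. By Plancherel's theorem, the symbol $||\xi_1|-|\xi_2||^{1/2}$ is admissible for free waves, and hence on $X^b\times X^b$. The symbol $1$ is admissible on $X^{2/5}\times X^{2/5}$. Now interpolate, noting that $\theta=(1-\kappa)b+2\kappa/5$ with $\kappa\le20\e$. The Schr\"odinger case is the same.
\end{proof}

For $\xi_1+\dots+\xi_4=0$ let $k_1\le\dots\le k_4$ be the numbers $|\xi_j|$ in increasing order, and put
\[
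W=\max\big(\langle k_4-k_1\rangle,\ \langle k_4-k_2\rangle\langle k_3-k_1\rangle\big)^{1/2-10\e}.
\]

\begin{lemma}\label{lem:quad}
We have
\[
\int W\prod_{j=1}^4|\hat u_j(\tau_j,\xi_j)|\lesssim\prod_{j=1}^4\|u_j\|_{X^\theta},
\]
the integral being over $\sum\tau_j=\sum\xi_j=0$. Moreover,
\begin{equation}\label{W}
W\gtrsim\langle k_4\rangle^{1-20\e}\qquad\text{if }k_1\le k_4/10 .
\end{equation}
\end{lemma}

\begin{proof}
For the first claim, group the functions in two pairs and apply Cauchy-Schwarz and Lemma \ref{lem:bil}. For the second, note that $k_3\ge k_4/3$ and $|k_4\pm k_3\pm k_2|=k_1$. If both signs are minus, then $k_2\le(k_4+k_1)/2$. Otherwise $k_2\le k_1$. So $k_4-k_2$ and $k_3-k_1$ are both $\gtrsim k_4$.
\end{proof}

By duality, a trilinear multiplier with positive output frequency $\xi=-\xi_4$, and with symbol bounded by $\gamma W\prod_{j\le3}\langle\xi_j\rangle^{r_j}$, maps $\prod_{j\le3}Z_T^{r_j}$ to $Y_T^*$ with norm $O(\gamma)$. We shall mostly use Lemma \ref{lem:quad} in this form.

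\begin{lemma}\label{lem:local}
Let $q$ be as in Proposition \ref{prop:NLS} and let $T\le1$. Then $\|q\|_{Y_1}\lesssim A^C$, and for $v\in Y_T$
\[
\|v\|_{Y_T}\lesssim A^C\big(\|v\|_{L_T^\infty L_x^2}+\|\mathcal L_qv\|_{Y_T^*}\big).
\]
\end{lemma}

\begin{proof}
For a time interval $I$ we have $\|\one_Iu_1u_2u_3\|_{Y^{-\theta}}\lesssim|I|^{1/4}\prod\|u_j\|_{L^6}$. Let $|I|\le cA^{-8}$. By conservation of mass, the norm of $q$ on $I$ is $O(A)$. The norm of $v$ on $I$ is then $\lesssim\|v\|_{L_T^\infty L_x^2}+\|\mathcal L_qv\|_{Y_T^*}$. Sum over $O(A^8)$ such intervals.
\end{proof}

\section{Proof of Proposition \ref{prop:NLS}}

We first construct solutions whose data are nearly localized in one frequency window.

\begin{lemma}\label{lem:window}
Let $q$ be as in Proposition \ref{prop:NLS} and let $\Lambda\gg A^2$. For each $f\in L^2$ there is a solution of $\mathcal L_qv=0$ on $[0,1]$ with
\[
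\|v(0)-e^{-D^2/4\Lambda^2}f\|_{L^2}\lesssim A^2\Lambda^{-1}\|f\|_{L^2},\qquad
\sup_{0\le t\le1}\|v(t)\|_{L^2}\le(A\Lambda)^C\|f\|_{L^2}.
\]
\end{lemma}

The proof occupies the next three subsections. Matrices are measured in the Hilbert-Schmidt norm, and $0\le t\le1$.

\subsection{The Lax pair}

Equation \eqref{NLS} is the compatibility condition of the Zakharov-Shabat system \cite{ZS}
\begin{equation}\label{Lax}
\psi_x=\begin{pmatrix}-i\lambda&q\\ \bar q&i\lambda\end{pmatrix}\psi,\qquad
\psi_t=\begin{pmatrix}-2i\lambda^2-i|q|^2&2\lambda q+iq_x\\ 2\lambda\bar q-i\bar q_x&2i\lambda^2+i|q|^2\end{pmatrix}\psi .
\end{equation}
If $\psi$ solves \eqref{Lax}, direct differentiation shows that $(v_1,v_2)=(\psi_1^2,\psi_2^2)$ solves
\begin{equation}\label{system}
(i\partial_t+\partial_x^2-4|q|^2)v_1=2q^2v_2,\qquad(-i\partial_t+\partial_x^2-4|q|^2)v_2=2\bar q^2v_1 .
\end{equation}
For any solution of \eqref{system} we have $\mathcal L_q(v_1+\bar v_2)=0$.

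Let $\Psi(\lambda;t,x,y)$ be the matrix solution of \eqref{Lax} that equals the identity at $(t,x)=(0,y)$. It is entire in $\lambda$ and has determinant $1$. We claim that
\begin{equation}\label{crude}
0\le\log|\Psi|\lesssim A^2\langle\lambda\rangle+A|x-y|\qquad\text{for }|\Im\lambda|\le2 .
\end{equation}
Indeed, for a nonzero solution $\psi$ put $\ell=\log|\psi|^2$ and $\omega=\psi_2\bar\psi_1/|\psi|^2$. Then
\begin{equation}\label{logx}
|\ell_x|\le2|\Im\lambda|+2|q|,\qquad|\omega|\le1,\qquad|\omega_x|\lesssim|\lambda|+|q| .
\end{equation}
For $|\Im\lambda|\le2$ we also have $\ell_t=4\Re(iq_x\omega)+O(\langle\lambda\rangle(1+|q|))$. Average this in $x$ against a bump function of unit size centered at $y$, and integrate by parts. The average of $\ell$ then has time derivative $O(A^2\langle\lambda\rangle)$. Together with the bound on $\ell_x$, this proves \eqref{crude}.

Now let $\eta=\Im\lambda>0$. Let $\psi^\pm$ be the Jost solutions of \eqref{Lax} that decay as $x\to\pm\infty$. They are analytic in $\lambda$. The decay persists in time because the second matrix in \eqref{Lax} is bounded. The defocusing sign enters through the identity
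\begin{equation}\label{mono}
\partial_x\big(|\psi_2|^2-|\psi_1|^2\big)=-2\eta|\psi|^2 .
\end{equation}
By \eqref{logx}, $|\psi|$ changes by a bounded factor on intervals of length $\min(A^{-2},\eta^{-1})$. Hence, with $P=\max(1,A^2/\eta)$,
\begin{equation}\label{pos}
|\psi_2^+|^2-|\psi_1^+|^2=2\eta\int_x^\infty|\psi^+|^2\gtrsim P^{-1}|\psi^+|^2,
\end{equation}
and likewise $|\psi_1^-|^2-|\psi_2^-|^2\gtrsim P^{-1}|\psi^-|^2$. The functions $m=\psi_1^+/\psi_2^+$ and $n=\psi_2^-/\psi_1^-$ therefore satisfy
\[
|m|,|n|<1,\qquad|1-mn|\gtrsim P^{-1}.
\]
From $m_x=-2i\lambda m+q-\bar qm^2$ we get $|m(x)|\le2\int_x^\infty e^{-2\eta(x'-x)}|q(x')|\,dx'$, and similarly for $n$. So $\mu=|m|+|n|$ obeys
\begin{equation}\label{mu}
\|\mu\|_{L^2_x}\lesssim A/\eta,\qquad\|\mu\|_{L^\infty_x}\lesssim A/\sqrt\eta .
\end{equation}

Split $\Psi=\Psi^++\Psi^-$ so that the columns of $\Psi^\pm$ are multiples of $\psi^\pm$. If $m',n'$ are the values of $m,n$ at $(0,y)$, then
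\begin{equation}\label{Psipm}
\Psi^+=\frac{\psi_2^+(t,x)}{\psi_2^+(0,y)}\frac{1}{1-m'n'}\begin{pmatrix}-mn'&m\\-n'&1\end{pmatrix},\quad
\Psi^-=\frac{\psi_1^-(t,x)}{\psi_1^-(0,y)}\frac{1}{1-m'n'}\begin{pmatrix}1&-m'\\n&-nm'\end{pmatrix}.
\end{equation}
The Wronskian $\psi_1^-\psi_2^+(1-mn)$ is constant. So the product of the two scalar factors in \eqref{Psipm} is $(1-mn)^{-1}(1-m'n')^{-1}$, and
\begin{equation}\label{prod}
|\Psi^+||\Psi^-|\lesssim P^2,\qquad|\Psi^+_{ij}\Psi^-_{ij}|\lesssim P^2\mu(t,x)\mu(0,y),\qquad|\Psi^\pm|\lesssim P|\Psi| .
\end{equation}
The matrix $\Psi(\bar\lambda)$ is obtained from $\Psi(\lambda)$ by conjugating the entries and exchanging both the rows and the columns. We define $\Psi^\pm$ in the lower half plane by the same rule.

\subsection{A kernel for the linearized equation}

Let $F$, $F^\pm$ and $G$ be the matrices with entries $\Psi_{ij}^2$, $(\Psi_{ij}^\pm)^2$ and $\Psi^+_{ij}\Psi^-_{ij}$. Then $F=F^++2G+F^-$ is entire. Put $\chi(\lambda)=e^{-\lambda^2/\Lambda^2}$ and $\oint=\int_{\R+i}-\int_{\R-i}$, and define
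\begin{equation}\label{kernel}
\mathcal K(t,x,y)=\frac1\pi\oint\chi F^+\,d\lambda=-\frac1\pi\oint\chi\,(F^-+2G)\,d\lambda .
\end{equation}
By \eqref{crude} and \eqref{prod} the integrals converge and may be differentiated in $(t,x)$. Each column of $\mathcal K$ solves \eqref{system}. Let $\mathcal K(t)$ be the integral operator with this kernel, and let $\Sigma=\operatorname{diag}(-1,1)$. We shall prove that, as operators on $L^2$,
\begin{equation}\label{Kbounds}
\|\mathcal K(0)-\Sigma e^{-D^2/4\Lambda^2}\|\lesssim A^2/\Lambda,\qquad\|\mathcal K(t)\|\le(A\Lambda)^C .
\end{equation}
Lemma \ref{lem:window} then follows, first for $f\in C_c^\infty$ and then by density, by taking $(v_1,v_2)^T=\mathcal K(t)\Sigma(f,\bar f)^T$ and $v=(v_1+\bar v_2)/2$.

For $t=0$ we move the contour to $\Im\lambda=\pm\Lambda$. There $\int|\chi||d\lambda|\lesssim\Lambda$. On the upper line $P=1$ and $\mu^2\lesssim A^2/\Lambda$. Also
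\[
\frac{\psi_2^+(0,x)}{\psi_2^+(0,y)}=\exp\Big(i\lambda(x-y)+\int_y^x\bar qm\Big),\qquad
\int|qm|\lesssim A^2/\Lambda,
\]
and similarly for $\psi_1^-$. So on the upper line
\begin{align*}
F^+&=e^{2i\lambda(x-y)}\big(\operatorname{diag}(0,1)+O(A^2/\Lambda)\big),\\
F^-&=e^{-2i\lambda(x-y)}\big(\operatorname{diag}(1,0)+O(A^2/\Lambda)\big),
\end{align*}
and the lower line is obtained by symmetry. Use the first formula in \eqref{kernel} for $x>y$ and the second for $x<y$. In both cases the main terms give $\pi^{-1}\Sigma\int_\R\chi e^{2i\lambda(x-y)}d\lambda$, which is the kernel of $\Sigma e^{-D^2/4\Lambda^2}$. The error terms give a kernel $O(A^2e^{-2\Lambda|x-y|})$. By \eqref{mu} and \eqref{prod}, $G$ contributes a kernel of Hilbert-Schmidt norm $O(A^2/\Lambda)$. This proves the first bound in \eqref{Kbounds}.

For general $t$ we keep the contour $\Im\lambda=\pm1$. By \eqref{mono} and \eqref{pos},
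\[
|\psi^+(t,x)|\lesssim Ae^{-(x-y)}|\psi^+(t,y)|\qquad(x\ge y).
\]
Using \eqref{crude} at $x=y$, we get $|F^+|\le e^{-2|x-y|+CA^2\langle\lambda\rangle}$ for $x\ge y$. The same bound holds for $F^-$ when $x\le y$. Put $r_0=C'A^4\Lambda^2$ with $C'$ large. In the region $|x-y|\ge r_0$, the two formulas \eqref{kernel} show that $\mathcal K$ is $O(e^{-|x-y|})$, apart from the contribution of $G$. That contribution has Hilbert-Schmidt norm $O(A^6\Lambda)$. By Schur's test, it only remains to prove
\begin{equation}\label{near}
|\mathcal K(t,x,y)|\le(A\Lambda)^C\qquad\text{for }|x-y|\le r_0 .
\end{equation}

\subsection{Proof of \eqref{near}}

We need two classical facts from the plane.
\begin{itemize}
\item[(a)] If a closed subset of a closed rectangle separates two of its points, then so does one of its components. This is the Phragm\'en-Brouwer property \cite{Ne}.
\item[(b)] Let $S\le B$ be continuous and subharmonic near the disc $|\lambda-\lambda_1|\le1/2$. Suppose that $S\le h_0$, where $h_0\ge0$, on a continuum that joins $\lambda_1$ to the boundary circle. Then $S(\lambda)\le h_0+CB|\lambda-\lambda_1|^{1/2}$ in the disc. This follows from Beurling's projection theorem \cite[Chapter III]{GM}.
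\end{itemize}

Fix $t,x,y$. Put $L=Ar_0$ and $Q=\{|\Re\lambda|\le L,\ |\Im\lambda|\le1\}$. By \eqref{crude}, the part of $\oint\chi F^+$ outside $Q$ is $O(1)$, and so is the integral of $|\chi F|$ over the vertical sides of $Q$.

The function $S=\log|\Psi|$ is smooth, subharmonic and symmetric about the real axis. Within distance $1$ of $Q$ it satisfies $0\le S\le B:=CA^2L$. Caccioppoli's inequality gives $\int_Q|\nabla S|^2\lesssim LB^2$, and hence
\begin{equation}\label{cacc}
\int_Q|\nabla S|\lesssim LB .
\end{equation}
Let $Q'=Q\cap\{\Im\lambda\ge B^{-2}\}$, and let $\mathcal N$ be the subset of $Q'$ where $|\Psi^+|=|\Psi^-|$. By \eqref{prod}, $S\le h_0:=\log(CA^2B^2)$ on $\mathcal N$. Put $h=h_0+C''$ with $C''$ large, and let $\Omega=\{\lambda\in Q:S>h\}$. Call a point of $\Omega$ on the top or bottom side of $Q$ \emph{positive} if $|\Psi^+|>|\Psi^-|$ there, and \emph{negative} if $|\Psi^+|<|\Psi^-|$. Equality cannot occur at such a point.

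We claim that no component of $\Omega$ contains both a positive and a negative point. Suppose that a path $\gamma$ in $\Omega$ joins two such points. By symmetry we may reflect it into $\Im\lambda\ge0$, so that both ends lie on the top side. Raise the points of $\gamma$ with $\Im\lambda<B^{-2}$ vertically to height $B^{-2}$. This gives a path $\gamma'$ in $Q'$ with the same ends.

The set $\mathcal N$ separates these ends in $Q'$. By (a), so does some component $\mathcal N_0$ of $\mathcal N$. Thus $\mathcal N_0$ meets the top side, and it meets $\gamma'$ at some point $\lambda_1$. Since $\lambda_1\notin\Omega$, it is one of the raised points. So $\Im\lambda_1=B^{-2}$, and there is $\lambda_2\in\gamma$ with $|\lambda_2-\lambda_1|\le B^{-2}$. Now (b), applied to $\mathcal N_0$, gives $S(\lambda_2)\le h_0+C\le h$. This contradicts $\lambda_2\in\Omega$ and proves the claim.

Define $\Theta=\min(1,S-h)$ on those components of $\Omega$ that contain a positive point, and $\Theta=0$ on the rest of $Q$. Then $\Theta$ is Lipschitz, and $|\nabla\Theta|\le|\nabla S|\one_{S\le h+1}$ almost everywhere. Since $F$ is entire and $|F|\le e^{2S}$, Green's formula and \eqref{cacc} give
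\[
\Big|\int_{\partial Q}\chi\Theta F\,d\lambda\Big|=2\Big|\int_Q\chi F\,\bar\partial\Theta\Big|\lesssim e^{2h}LB .
\]
Finally, $|F^+-\Theta F|\lesssim e^{2h}$ on the top and bottom sides. To see this, recall from \eqref{prod} that the smaller of $|\Psi^\pm|$ is $O(A^2)$ there. If $S\le h+1$, both $|\Psi^\pm|$ are therefore $O(e^h)$. At a positive point with $S>h+1$ we have $\Theta=1$, and $F^+-F=-F^--2G=O(A^4)$. At a negative point we have $\Theta=0$ by the claim, and $F^+=O(A^4)$.

It follows that $|\mathcal K|\lesssim e^{2h}LB$. This proves \eqref{near}, and with it Lemma \ref{lem:window}. \qed

\subsection{End of the proof}

Let $\Gamma$ be the supremum of the $L^2$ operator norms of the propagator of $\mathcal L_q$ from time $t'$ to time $t$, over $0\le t'\le t\le1$. It is finite because $q$ is bounded. We estimate the solution with data $f$, $\|f\|_{L^2}=1$, at time $t'=0$. The argument is the same for any other $t'$. In this subsection we may take $\e=1/100$, so that all constants are absolute.

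By Lemma \ref{lem:local}, $q$ has an extension from $[0,1]$ with $\|q\|_{Y^b}\le A_1$, where $A\le A_1\le A^C$. Cut the frequency axis into intervals $I$ of length $d=CA_1^8$, with $C$ large. Call $I$ \emph{bad} if $\|P_{I'}q\|_{Y^b}>d^{-1/4}A_1$ for $I'=I$ or for a neighbor $I'$ of $I$. There are at most $3d$ bad intervals.

Let $v^0$ be the free Schr\"odinger wave whose data is the part of $f$ in the good intervals. Expand $qv^0=\sum P_{I'}q\,P_Iv^0$. The terms where $I'$ and $I$ are neither equal nor adjacent are estimated together by Lemma \ref{lem:bil}. The other terms are almost orthogonal, and we estimate them in $L^4\times L^4$. This gives $\|qv^0\|_{L^2([0,1]\times\R)}\lesssim d^{-1/4}A_1$. Hence, on $[0,1]$,
\[
\|\mathcal L_qv^0\|_{L^1_tL^2_x}\lesssim\|q\|_{L_t^4L_x^\infty}\|qv^0\|_{L^2_{tx}}\lesssim d^{-1/4}A_1^2 .
\]
By Duhamel's formula, the exact solution with data $v^0(0)$ has $L^2$ norm at most $1+\Gamma/4$.

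For each bad $I$, move the center of $I$ to the origin by a Galilean transformation, and apply Lemma \ref{lem:window} to $P_If$ with $\Lambda=CA^2d^2$. We obtain a solution of norm at most $(A\Lambda)^C$ whose data is within $O(A^2/\Lambda+d^2/\Lambda^2)$ of $P_If$. These errors add up to at most $1/4$, and they are propagated with a factor at most $\Gamma$. Altogether
\[
\Gamma\le1+3d(A\Lambda)^C+\Gamma/2,
\]
which proves Proposition \ref{prop:NLS}. \qed

\begin{corollary}\label{cor:stab}
There is an absolute constant $C_*\ge1$ such that the following holds for $q$ as in Proposition \ref{prop:NLS} and $T\le1$. First, $\|q\|_{Y_T}\lesssim A^{C_*}$, and for $v\in Y_T$
\begin{equation}\label{inhom}
\|v\|_{Y_T}\lesssim A^{C_*}\big(\|v(0)\|_{L^2}+\|\mathcal L_qv\|_{Y_T^*}\big).
\end{equation}
Second, if $\tilde q\in Y_T$ and
\[
\delta:=\|\tilde q(0)-q(0)\|_{L^2}+\|i\tilde q_t+\tilde q_{xx}-2|\tilde q|^2\tilde q\|_{Y_T^*}\ll A^{-3C_*},
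\]
then $\|\tilde q-q\|_{Y_T}\lesssim A^{C_*}\delta$.
\end{corollary}

\begin{proof}
Let $v_1$ solve $(i\partial_t+\partial_x^2)v_1=\mathcal L_qv$ with zero data. Then $|\mathcal L_q(v-v_1)|\le6|q|^2|v_1|$, and this has $L^2_{xT}$ norm $\lesssim A^C\|\mathcal L_qv\|_{Y_T^*}$. Duhamel's formula and Proposition \ref{prop:NLS} bound $v$ in $L_T^\infty L_x^2$. Lemma \ref{lem:local} then gives \eqref{inhom}.

Applying \eqref{inhom} to $\tilde q-q$, we see that $\Delta=\|\tilde q-q\|_{Y_T}$ satisfies $\Delta\lesssim A^{C_*}(\delta+A^{C_*}\Delta^2+\Delta^3)$. The same is true on every shorter interval, and we conclude by continuity in $T$.
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlin}

Throughout this section $T\le1$, and $u,u'$ are solutions of \eqref{mBO} with $Z_T^\sigma$ norm at most $R$. The objects $\rho,g,\mathcal P$ are attached to $u$ as in Section \ref{sec:gauge}.

\subsection{Estimates for the gauge}

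\begin{lemma}\label{lem:gauge}
If $f$ and $w$ have spectrum in $[K/2,2K]$, then
\begin{gather}
\|gf\|_{Y_T^*}\lesssim K^{20\e}\|f\|_{Y_T^*},\label{ga}\\
\|(i\partial_t+\partial_x^2)(gw)-g\mathcal Pw\|_{Y_T^*}\lesssim K^{-1/50}\|w\|_{Y_T},\label{gb}\\
\|w\|_{Y_T}\lesssim\|w(0)\|_{L^2}+\|\mathcal Pw\|_{Y_T^*}+K^{20\e}\|gw\|_{Y_T}.\label{gc}
\end{gather}
\end{lemma}

\begin{proof}
We work on the time interval $[-1,2]$, and multiply $u$ by a smooth time cutoff equal to $1$ there. Let $\tilde u$ be the function whose space-time Fourier transform is $|\hat u|$, and define $\tilde\zeta$ in the same way. Below, $\zeta$ has spectrum in $[K/4,4K]$. By Lemma \ref{lem:bil},
\begin{equation}\label{lohi}
\|u_\lo\zeta\|_{L^2}\le\|\tilde u_\lo\tilde\zeta\|_{L^2}\lesssim K^{-1/2+10\e}\|\zeta\|_{Y^\theta}.
\end{equation}

\emph{The potentials.} We claim that
\begin{equation}\label{pot}
\|V_\pm\zeta\|_{L^{4/3}([-1,2]:L^2)}\lesssim K^{-1/50}\|\zeta\|_{Y^\theta}.
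\end{equation}
By the symbol bounds of Section \ref{sec:gauge}, the terms $\Phi_t-V_0$, $\Phi_{xx}$ and $\Phi_x^2$ contribute, in $L^2_{tx}$, at most a constant times
\[
M\big(\|\tilde u_\lo\|_{L^\infty}+\|(\tilde u^3)_\lo\|_{L^\infty}\big)\|\tilde u_\lo\tilde\zeta\|_{L^2}\lesssim M^2K^{-1/2+10\e}\|\zeta\|_{Y^\theta}.
\]
This is acceptable.

Next we treat $V_0$. In the region \eqref{V0}, relabel the frequencies so that $|\xi_1|\le\dots\le|\xi_4|$. Then $|\xi_3|\gtrsim M$, and so
\[
1\lesssim M^{1/4-3\sigma}\cdot\langle\xi_1\rangle^\sigma\langle\xi_4\rangle^\sigma\langle|\xi_4|-|\xi_1|\rangle^\sigma\cdot\langle\xi_3\rangle^{\sigma-1/4}.
\]
With these weights, the pair $(\xi_1,\xi_4)$ gives a function bounded in $L^2_{tx}$, by Lemma \ref{lem:bil}. The pair $(\xi_2,\xi_3)$ gives $\tilde u\,\langle D\rangle^{\sigma-1/4}\tilde u$, which is bounded in $L_t^\infty L_x^2$ since $H^{1/4}\subset L^4$. The symbol of $V_0$ is $O(M/|\eta|)$. Plancherel's theorem in $t$ and Cauchy-Schwarz in $x$ therefore show that the spatial Fourier transform of $V_0$ at the point $\eta$ has $L_t^2$ norm $\lesssim|\eta|^{-1}M^{5/4-3\sigma}$. Integrating over $K^{-10}\le|\eta|<1$, we get
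\[
\|V_0\|_{L_t^2L_x^\infty}\lesssim M^{-1/4+3\beta}\log K\lesssim K^{-1/50}.
\]
Since $Y^\theta\subset L_t^4L_x^2$, this proves \eqref{pot}. Now \eqref{gb} follows from \eqref{conj}.

\emph{Proof of \eqref{ga}.} Let $\phi\in C_c^\infty((-1,2))$ equal $1$ on $[0,1]$, and put $\mathsf g=\phi\bar g$. By duality it suffices to show that
\[
\|\mathsf g\zeta\|_{Y^\theta}\lesssim K^{20\e}\|\zeta\|_{Y^\theta}
\]
when $\zeta$ has spectrum in $[K/3,3K]$. By \eqref{conj}, \eqref{pot} and two applications of \eqref{lohi},
\[
\|(i\partial_t+\partial_x^2)(\mathsf g\zeta)-\mathsf g(i\partial_t+\partial_x^2)\zeta\|_{Y^{-\theta}}\lesssim K^{20\e}\|\zeta\|_{Y^\theta}.
\]
For dyadic $L\ge1$ let $Q_L$ be the projection to $L\le\langle\tau+\xi^2\rangle<2L$. Split $\zeta=Q_{>L}\zeta+Q_{\le L}\zeta$ and apply the last estimate to the second piece. This gives
\[
\|Q_L(\mathsf g\zeta)\|_{L^2}\lesssim\|Q_{>L}\zeta\|_{L^2}+L^{-1}\|Q_{\le L}\zeta\|_{Y^1}+L^{\theta-1}K^{20\e}\|\zeta\|_{Y^\theta}.
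\]
Multiply by $L^\theta$ and take the $\ell^2$ norm in $L$. The first two terms are controlled by Schur's test, and the third is summable because $\theta<1/2$.

\emph{Proof of \eqref{gc}.} By duality and \eqref{lohi}, $\|\rho w_x\|_{Y_T^*}\lesssim K^{-1/2+10\e}\|u_\lo w_x\|_{L^2_{xT}}$. Since $|w_x|\lesssim|(gw)_x|+M|gw|$, another use of \eqref{lohi} gives $\|\rho w_x\|_{Y_T^*}\lesssim K^{20\e}\|gw\|_{Y_T}$.
\end{proof}

\subsection{Reduction to the cubic Schr\"odinger equation}

We localize with a sharp cutoff whose endpoints carry little mass. By the pigeonhole principle, there is an interval $J$ with
\[
[1.1K,1.4K]\subset J\subset[K,1.5K]
\]
such that the parts of $u$ and $u'$ with $|\xi|$ within $K^{3/4}$ of $\partial J$ have $Z_T^0$ norm $\lesssim K^{-\sigma-1/8}$. Put
\[
\ell(\xi)=(\xi/2)^{1/2}\one_J(\xi),\qquad p=\ell(D)u,\qquad p'=\ell(D)u' .
\]
Then $p$ and $p'$ have $Y_T$ norm $\lesssim K^\beta$, and $|p|^2p$ has spectrum in $[K/2,2K]$.

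\begin{proposition}\label{prop:red}
We have
\begin{equation}\label{red1}
\|\mathcal Pp-2|p|^2p\|_{Y_T^*}\lesssim K^{-1/25},
\end{equation}
and $\tilde q=gp$ satisfies
\begin{equation}\label{red2}
\|i\tilde q_t+\tilde q_{xx}-2|\tilde q|^2\tilde q\|_{Y_T^*}\lesssim K^{-1/60}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{mBO}, $\mathcal Pp=\frac13D\ell(D)(u^3)-\rho Dp$. The cubic term has symbol $\frac13\xi\ell(\xi)=O(K^{3/2})$, where $\xi=\xi_1+\xi_2+\xi_3\sim K$. We split it into three regions and apply Lemma \ref{lem:quad} in each.

\emph{Region I: two of the inputs lie in $[-M,M]$.} There are three choices of the pair, and together they give $D\ell(D)(\rho u)$. The difference from $\rho Dp$ has symbol $\xi\ell(\xi)-\xi_3\ell(\xi_3)$, with $|\xi-\xi_3|\le2M$. This is $O(K^{1/2}M)$ unless $\xi_3$ is within $2M$ of $\partial J$. By \eqref{W} and the choice of $J$, the contribution is
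\[
\lesssim K^{3/2}K^{-1+20\e}K^{-\sigma}\big(M/K+K^{-1/8}\big)\lesssim K^{-1/8+C\beta}.
\]

\emph{Region II: $k_4-k_1\le K^{1/2}$.} Here all $|\xi_j|$ equal $\xi+O(K^{1/2})$, so exactly one input is negative. By symmetry we may take it to be $\xi_2$ and use the symbol $\xi\ell(\xi)$. Since $u$ is real, $2|p|^2p$ has symbol $2\ell(\xi_1)\ell(-\xi_2)\ell(\xi_3)$. The two symbols differ by $O(K)$, unless all $|\xi_j|$ are within $K^{1/2}$ of $\partial J$. Using only $W\ge1$, we bound the difference by
\[
K^{3/2-3\sigma}\big(K^{-1/2}+K^{-1/8}\big)\lesssim K^{-1/8+C\beta}.
\]

\emph{Region III: the rest.} This region also contains the part of $2|p|^2p$ not yet used. If $k_1\le k_4/10$, we use \eqref{W}, together with the fact that one input is $\gtrsim K$ and a second exceeds $M$. This gives
\[
K^{3/2}W^{-1}\prod_{j\le3}\langle\xi_j\rangle^{-\sigma}\lesssim K^{1/2+20\e-\sigma}M^{-\sigma}\lesssim K^{-1/20+C\beta}.
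\]
If $k_1>k_4/10$, all frequencies are comparable to $K$ and $W\ge K^{1/4-5\e}$. The same quantity is then $\lesssim K^{-1/4+C\beta}$.

This proves \eqref{red1}. The bound \eqref{red2} follows from \eqref{red1}, \eqref{ga}, \eqref{gb} and $|g|=1+O(K^{-10})$.
\end{proof}

\subsection{Differences of solutions}

Let $z=u-u'$. Fix a real $\varphi\in C_c^\infty((1.2,1.3))$ equal to $1$ on $[1.22,1.28]$, and put $w=\varphi(D/K)z$.

\begin{proposition}\label{prop:diff}
We have
\[
\|\mathcal Pw-4|p|^2w-2p^2\bar w\|_{Y_T^*}\lesssim\big(K^{-1/25}+K^\beta\|p-p'\|_{L^4_{xT}}\big)\|z\|_{Z_T^0}.
\]
\end{proposition}

\begin{proof}
The function $iw_t+w_{xx}$ is the average of $D\varphi(D/K)(u_1u_2z)$ over the three pairs $(u_1,u_2)=(u,u),(u,u'),(u',u')$. The symbol is $\xi\varphi(\xi/K)$, and $\xi_3$ is the frequency of $z$. Put $Z=\|z\|_{Z_T^0}$.

\emph{Region I: $|\xi_1|,|\xi_2|\le M$.} Replacing the symbol by $\xi_3\varphi(\xi_3/K)$ changes it by $O(M)$. By \eqref{W} this costs $MK^{-1+20\e}Z$. What remains is
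\[
\rho Dw-\tfrac13z_\lo(2u_\lo+u'_\lo)Dw .
\]
The first term cancels the term $i\rho w_x$ in $\mathcal Pw$. The second is $\lesssim K^{20\e}Z\|w\|_{Y_T}\lesssim K^{20\e-\sigma}Z$.

\emph{Region II: $k_4-k_1\le K^{1/2}$.} The support of $\varphi(\cdot/K)$ lies well inside $J$. So the symbol differs by $O(K^{1/2})$ from $2\ell(|\xi_1|)\ell(|\xi_2|)\varphi(|\xi_3|/K)$, and this difference costs $K^{1/2-2\sigma}Z$. Put $p_j=\ell(D)u_j$. The three possible positions of the negative input give the part in Region II of
\begin{equation}\label{mixed}
2(p_1\bar p_2+\bar p_1p_2)w+2p_1p_2\bar w .
\end{equation}

\emph{Region III: the rest,} including the rest of \eqref{mixed}. If $k_1\le k_4/10$, then \eqref{W} applies and $\max(|\xi_1|,|\xi_2|)>M$. Otherwise all frequencies are comparable to $K$ and $W\ge K^{1/4-5\e}$. In both cases
\[
KW^{-1}\langle\xi_1\rangle^{-\sigma}\langle\xi_2\rangle^{-\sigma}\lesssim K^{-1/20+C\beta}.
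\]

Finally, by H\"older's inequality, \eqref{mixed} differs from $4|p|^2w+2p^2\bar w$ by $O(K^\beta\|p-p'\|_{L^4_{xT}}Z)$ in $L^{4/3}_{xT}$.
\end{proof}

\subsection{Transfer between frequencies}

\begin{lemma}\label{lem:flux}
Let $u$ be an $H^\infty$ solution and $N\ge1$. Let $a(\xi)$ be real, even, $1$-Lipschitz and zero on $[-N,N]$. Then for $0\le t\le T$
\[
\big|\langle a(D)u(t),u(t)\rangle-\langle a(D)u_0,u_0\rangle\big|\lesssim N^{-1/3}.
\]
\end{lemma}

\begin{proof}
After symmetrization, the increment is a quadrilinear form in $\one_{[0,t]}u$ whose symbol is a constant times $\mathsf m=\sum_{j=1}^4\xi_ja(\xi_j)$. This vanishes unless $k_4\ge N$. The function $\xi a(\xi)$ is odd, and its derivative is at most $2|\xi|$ in modulus.

The two largest frequencies add up to $O(k_2)$, so $|\mathsf m|\lesssim k_4k_2$. We use this, with \eqref{W}, when $k_1\le k_4/10$. We also have $|\mathsf m|\lesssim k_4(k_4-k_1)$. Indeed, if two frequencies are positive and two negative, we pair opposite signs, and otherwise $k_4\ge3k_1$. We use this when $k_1>k_4/10$. In both cases
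\[
|\mathsf m|\,W^{-1}\prod_{j\le4}\langle\xi_j\rangle^{-\sigma}\lesssim k_4^{-1/2+C\beta},
\]
and Lemma \ref{lem:quad} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $s_0<s<1/2$. From \cite{KT} we use only that $H^\infty$ data give global $H^\infty$ solutions of \eqref{mBO}. These conserve mass and energy.

\subsection{A priori estimates}

\begin{proposition}\label{prop:apriori}
For each $R_0$ there is $T_0\in(0,1]$ such that every $H^\infty$ solution with $\|u_0\|_{H^s}\le R_0$ satisfies $\|u\|_{Z_{T_0}^\sigma}\le R_0+1$.
\end{proposition}

\begin{proof}
Put $R=2R_0+2$. By continuity in $T$, it suffices to show that for $T\le T_0$ the bound $\|u\|_{Z_T^\sigma}\le R$ implies $\|u\|_{Z_T^\sigma}\le R_0+1$.

Let $q$ be a Schwartz solution of \eqref{NLS} with $\|q(0)-(gp)(0)\|_{L^2}\le K^{-1}$. Since $s>1/2-\e$, Corollary \ref{cor:stab} applies with $A\sim K^\e$. Together with \eqref{red2}, it gives $\|gp\|_{Y_T}\lesssim K^{C_*\e}$. By \eqref{gc} and \eqref{red1},
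\[
\|p\|_{Y_T}\lesssim K^\e+\|gp\|_{L^6_{xT}}^3+K^{20\e}\|gp\|_{Y_T}\lesssim K^{(3C_*+20)\e}=K^{\beta-\e}.
\]
Therefore $\|P_{[1.1K,1.4K]}u\|_{Z_T^\sigma}\lesssim K^{-\e}$. Sum over a geometric sequence of values of $K$, and recall that $u$ is real. We find $K_1=K_1(R)$ with $\|P_{\{|\xi|>K_1\}}u\|_{Z_T^\sigma}\le1/2$.

For the low frequencies, Bernstein's inequality gives
\[
\|P_{[-K_1,K_1]}u\|_{Z_T^\sigma}\le R_0+CK_1^2T^{1/2}\|u\|_{L_T^\infty L_x^3}^3 .
\]
This is at most $R_0+1/2$ if $T_0$ is small in terms of $R$.
\end{proof}

\begin{proposition}\label{prop:global}
The bound \eqref{growth} holds for $H^\infty$ solutions.
\end{proposition}

\begin{proof}
We use an almost conserved energy, as in the $I$-method \cite{CKSTT}. For $N\ge1$ put
\[
a_N(\xi)=\min\big(|\xi|,N^{1-2s}|\xi|^{2s}\big),\qquad
E_N(u)=\tfrac12\langle a_N(D)u,u\rangle+\tfrac1{12}\|u\|_{L^4}^4 .
\]
Then $\|u\|_{H^s}^2\lesssim\|u\|_{L^2}^2+E_N(u)$. Rescale by \eqref{scaling} with $\nu^{2s}=N^{1-2s}$. This gives $E_N(u_\nu(0))\le E_0$, with $E_0$ depending only on $R$.

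As long as $E_N(u_\nu)\le E_0+1$, the $H^s$ norm of $u_\nu$ is bounded in terms of $R$. So Proposition \ref{prop:apriori} applies on time steps of a fixed length. The energy $E$ is conserved, and $E-E_N$ is the quadratic form with symbol $(|\xi|-a_N)/2$. By Lemma \ref{lem:flux}, $E_N(u_\nu)$ changes by $O(N^{-1/3})$ in each step.

For large $N$ it follows that $\|u_\nu(t)\|_{H^s}\lesssim1$ up to time $cN^{1/3}$. Scaling back, $\|u(t)\|_{H^s}\lesssim\nu^s=N^{1/2-s}$ up to time $cN^{1/3}\nu^{-2}\ge cN^{1/4}$. Take $N\sim(1+t)^4$.
\end{proof}

\subsection{The difference estimate}

\begin{proposition}\label{prop:Lip}
Let $T\le1$, and let $u,u'$ be solutions of \eqref{mBO} with $Z_T^\sigma$ norm at most $R$. Then
\[
\|u-u'\|_{Z_T^0}\le C(R)\|u(0)-u'(0)\|_{H^{1/4}}.
\]
\end{proposition}

\begin{proof}
Let $z$ and $w$ be as in Proposition \ref{prop:diff}, and put $\Delta=\|z\|_{Z_T^0}+\|z(0)\|_{H^{1/4}}$. We claim that for all large $K$
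\begin{equation}\label{claim}
\|w\|_{Y_T}\lesssim K^{-1/100}\Delta .
\end{equation}
If $\Delta\ge K^{-2/5}$, this follows from $\|w\|_{Y_T}\lesssim K^{-\sigma}$. So assume $\Delta<K^{-2/5}$. Then, using \eqref{gdiff},
\[
\|p(0)-p'(0)\|_{L^2}\lesssim K^{1/4}\Delta\le K^{-3/20},\qquad\|g-g'\|_{L^\infty_{xT}}\lesssim K^{-1/3}.
\]
Let $q$ be a Schwartz solution of \eqref{NLS} with $\|q(0)-(gp)(0)\|_{L^2}\le K^{-1}$. Apply Corollary \ref{cor:stab} with $A\sim K^\beta$, and \eqref{red2} for both $u$ and $u'$. This gives
\[
\|gp-q\|_{Y_T}+\|g'p'-q\|_{Y_T}\lesssim K^{-1/70}.
\]
In particular $\|p-p'\|_{L^4_{xT}}\lesssim K^{-1/70}$. By Proposition \ref{prop:diff},
\begin{equation}\label{Pw}
\|\mathcal Pw-4|p|^2w-2p^2\bar w\|_{Y_T^*}\lesssim K^{\beta-1/70}\Delta .
\end{equation}
We multiply by $g$ and use \eqref{ga} and \eqref{gb}. By H\"older's inequality,
\[
\big\|g(4|p|^2w+2p^2\bar w)-4|q|^2gw-2q^2\overline{gw}\big\|_{L^{4/3}_{xT}}\lesssim K^{\beta-1/70}\Delta .
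\]
Hence $\|\mathcal L_q(gw)\|_{Y_T^*}\lesssim K^{-1/80}\Delta$. Also $\|w(0)\|_{L^2}\lesssim K^{-1/4}\Delta$. So \eqref{inhom} gives $\|gw\|_{Y_T}\lesssim K^{-1/90}\Delta$.

It follows that $\|w\|_{L^4_{xT}}\lesssim K^{-1/90}\Delta$, and then \eqref{Pw} gives $\|\mathcal Pw\|_{Y_T^*}\lesssim K^{-1/100}\Delta$. Now \eqref{gc} yields \eqref{claim}.

Sum \eqref{claim} over a geometric sequence of values of $K$. We find $K_1=K_1(R)$ with $\|P_{\{|\xi|>K_1\}}z\|_{Z_T^0}\le\Delta/2$. For the low frequencies we use Bernstein's inequality and $\|u^3-u'^3\|_{L^1_x}\lesssim\|z\|_{L^2_x}$. The result is
\[
\|z\|_{Z_T^0}\lesssim\|z(0)\|_{H^{1/4}}+K_1^{3/2}\Big(\int_0^T\|z\|_{Z_t^0}^2\,dt\Big)^{1/2}.
\]
This holds with the same constants for every smaller $T$. Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Existence, uniqueness and continuity}

By scaling we may take $T=1$. Propositions \ref{prop:apriori} and \ref{prop:global}, applied on finitely many consecutive intervals, show that an $H^\infty$ solution has $\|u\|_{Z_1^\sigma}$ bounded in terms of $\|u_0\|_{H^s}$. Lemma \ref{lem:flux} with $a(\xi)=(|\xi|^{2s}-N^{2s})_+$ then gives
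\begin{equation}\label{tail}
\sup_{0\le t\le1}\|P_{\{|\xi|\ge2N\}}u(t)\|_{H^s}^2\lesssim\|P_{\{|\xi|\ge N\}}u_0\|_{H^s}^2+N^{-1/3}.
\end{equation}

Let $u_{0,n}\in H^\infty$ converge to $u_0$ in $H^s$. By Proposition \ref{prop:Lip}, the solutions $u_n$ form a Cauchy sequence in $C([0,1]:L^2)$. By \eqref{tail}, their high frequency tails are uniformly small in $H^s$. So they converge in $C([0,1]:H^s)$. The limit $u$ solves \eqref{mBO}, since $H^s\subset L^3$. It lies in $Z_1^\sigma$ by weak compactness, and it inherits \eqref{growth} and \eqref{tail}.

Proposition \ref{prop:Lip} gives uniqueness in $Z_1^\sigma$ and the estimate \eqref{weakLip}. Continuity of $u_0\mapsto u$ follows from \eqref{weakLip} and \eqref{tail}. This proves Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:foc}}

The mechanism is the modulational instability of Benjamin and Feir \cite{BF}. We follow it for a logarithmically long time by means of approximate solutions of high order, a method due to Grenier \cite{Gr}.

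We may assume $0<s<1/2$. Fix an integer $r$ with $r(1/2-s)>1$. Let $h>0$ be small and put $N=h^{-r}$. We look for
\[
u=h^{r/2-1}\sum_{j\text{ odd}}U_j(\tau,y,\vartheta)e^{ij(Nx-N^2t)},\qquad U_{-j}=\overline{U_j},
\]
where $\tau=t/h^2$, $y=x-2Nt$ and $\vartheta=y/h$. The amplitudes will be smooth, compactly supported in $y$, and trigonometric polynomials in $\vartheta$. On such terms $\Hi$ acts as $-i\operatorname{sgn}j$, up to errors smaller than any power of $h$. Write $\partial=\partial_\vartheta+h\partial_y$ and $(U^3)_j=\sum_{j_1+j_2+j_3=j}U_{j_1}U_{j_2}U_{j_3}$. For $j\ge1$ the focusing equation becomes
\begin{equation}\label{WKB}
\big[(j-j^2)h^{2-2r}+2i(j-1)h^{1-r}\partial+i\partial_\tau+\partial^2\big]U_j+\tfrac13(j-ih^{r-1}\partial)(U^3)_j=0 .
\end{equation}

We solve \eqref{WKB} by a formal series $U_j=\sum_{n,m\ge0}h^n\mu^mU_j^{n,m}$. Take $a\in C_c^\infty$ with $0\le a\le1$ and $a=1$ on $[-1,1]$, and a real nonzero $a_1\in C_c^\infty((-1,1))$. The equations for $j=1$ at the orders $(n,m)=(0,0)$ and $(0,1)$ are satisfied by
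\[
U_1^{0,0}=a(y)e^{ia(y)^2\tau},\qquad U_1^{0,1}=(1+i)a_1(y)e^{i\tau}e^\tau\cos\vartheta .
\]
The other coefficients are found by induction on $n+m$. We claim that they are independent of $\vartheta$ when $m=0$, and that they and all their derivatives are $O(\langle\tau\rangle^Ce^{m\tau})$ for $\tau\ge0$, with $C$ depending on the coefficient and the derivative.

For $j\ge3$, \eqref{WKB} expresses $U_j^{n,m}$ through coefficients with smaller $n$, and only finitely many $j$ occur at each order. For $j=1$, the function $U=U_1^{n,m}$ must solve
\[
iU_\tau+U_{\vartheta\vartheta}+2a^2U+a^2e^{2ia^2\tau}\bar U=f,
\]
where $f$ is already known and obeys the claimed bounds. We take zero data at $\tau=0$. If $m\ge1$, we use
\[
\partial_\tau\|U\|_{L^2_\vartheta}\le\|U\|_{L^2_\vartheta}+\|f\|_{L^2_\vartheta}
\]
for each fixed $y$. If $m=0$, we write $U=e^{ia^2\tau}(w_1+iw_2)$. The homogeneous system is then $\partial_\tau w_1=0$, $\partial_\tau w_2=2a^2w_1$, which has linear growth. Derivatives are estimated by differentiating the equation. This proves the claim.

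Fix an integer $L$ with $\alpha(L-rk)>r/2+rk$. Put $\tau_*=(L-1)\log(1/h)$ and $t_*=h^2\tau_*$. Truncate the series at $n+m\le n_0$, and let $u_{\rm app}$ and $u_{\rm app}'$ be the functions obtained with $\mu=h^L$ and with $\mu=0$. On $[0,t_*]$ we have $\mu e^\tau\le h$. So both functions solve the equation up to an error $O(h^{n_0-C})$ in $H^2$, where $C$ depends only on $r$. Their $H^s$ norms at $t=0$ are $O(h^{r(1/2-s)-1})$, which tends to $0$. The term $U_1^{0,1}$ dominates their difference, and so
\begin{equation}\label{sep}
\|(u_{\rm app}-u_{\rm app}')(0)\|_{H^k}\lesssim h^{L-rk},\qquad
\|(u_{\rm app}-u_{\rm app}')(t_*)\|_{H^{-k}}\gtrsim h^{r/2+rk}.
\end{equation}

Let $u$ be the exact solution with data $u_{\rm app}(0)$. Put $z=u-u_{\rm app}$ and $\|z\|_*^2=\|z\|_{L^2}^2+N^{-4}\|z_{xx}\|_{L^2}^2$. For small $h$ we have $|\partial_x^ju_{\rm app}|\le Ch^{r/2-1}N^j$ for $j\le3$, with $C$ independent of $n_0$. As long as $\|z\|_*\le N^{-1}$, the usual energy estimate therefore gives
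\[
\frac d{dt}\|z\|_*\le C_0h^{-2}\|z\|_*+O(h^{n_0-C}),
\]
with $C_0$ independent of $n_0$. Choose $n_0$ large. By Gronwall's inequality and the local theory, $u$ exists on $[0,t_*]$ and satisfies $\|z\|_*\lesssim h^{n_0-C-C_0L}$ there. The same holds for the solution $u'$ with data $u_{\rm app}'(0)$. Hence \eqref{sep} holds for $u-u'$ as well. Letting $h\to0$ proves the theorem. \qed

\end{document}
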